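\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\J}{\mathcal J}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Conf}{Conf}

\begin{document}

\title{Knotted monotone tori with equal disk potentials\\ in del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the disk potential does not determine a monotone Lagrangian torus in a closed symplectic four-manifold up to Hamiltonian isotopy, not even up to finitely many choices. Every monotone del Pezzo surface of degree at most four contains infinitely many monotone tori that have the same potential and are Lagrangian isotopic, but are pairwise not Hamiltonian isotopic. They form an orbit of one symplectomorphism that is smoothly isotopic to the identity, and for such orbits the bound on the degree is sharp. We distinguish the tori by a new Hamiltonian invariant: a free homotopy class of loops in the base of a conic fibration, punctured at the critical values.
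\end{abstract}

\tableofcontents

\section{Introduction}

The Lagrangian knot problem \cite{EP} asks when two Lagrangian submanifolds are Hamiltonian isotopic. For monotone tori the answer has been known to be subtle since Chekanov's example \cite{Ch}. The principal invariant is the count of holomorphic disks of Maslov index two, used by Eliashberg and Polterovich \cite{EP} and now called the \emph{disk potential}. In mirror symmetry it is the restriction of the Landau--Ginzburg superpotential to the chart of the mirror that belongs to the torus \cite{Au}.

For del Pezzo surfaces this invariant has been very effective. Vianna \cite{Vi16,Vi17} used it to find infinitely many monotone tori. Pascaleff and Tonkonog \cite{PT} proved its wall-crossing formula, Tonkonog \cite{To} identified its periods with quantum periods, and Venugopalan and Woodward \cite{VW} gave a tropical formula for it in the almost toric setting. These results leave open whether the potential remembers the torus. To our knowledge, no two monotone tori in a closed four-manifold have been shown to be Hamiltonian non-isotopic while having the same disk counts, homology classes included.

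A natural source of candidates is the symplectic mapping class group. Seidel \cite{Se99} knotted Lagrangian spheres with squared Dehn twists. Khovanov and Seidel \cite{KS} showed that a matching sphere in an $A_n$ Milnor fiber remembers the plane curve over which it lies, and Keating \cite{Ke} constructed many monotone Lagrangians in affine hypersurfaces. Those arguments rest on Floer theory in open manifolds. In closed del Pezzo surfaces, Seidel \cite{Se08} and Evans \cite{Ev11} detected symplectic mapping classes by the motion of marked points on a holomorphic sphere. A nontrivial mapping class may nevertheless fix the Hamiltonian isotopy class of a given torus. In this paper we attach to each monotone torus a loop on such a marked sphere, and the loop records how the torus is moved.

\subsection{Main result}

A closed connected symplectic four-manifold $(X,\omega)$ is \emph{monotone} if, after scaling, $[\omega]=c_1(X)$. By work of Gromov, McDuff, Taubes, Liu and Ohta--Ono, it is then symplectomorphic to a del Pezzo surface with a K\"ahler form, and it is determined up to symplectomorphism by its diffeomorphism type; see \cite{Sa}. Its \emph{degree} is $c_1^2$. A Lagrangian torus $L\subset X$ is \emph{monotone} if $\omega=\mu/2$ on $H_2(X,L)$, where $\mu$ is the Maslov class. We use the finest form of the disk potential,
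\[
W_L=\sum_{\mu(\beta)=2} n_\beta\, e^{\beta}\ \in\ \mathbb Z[H_2(X,L)],
\]
where $n_\beta$ counts the holomorphic disks of class $\beta$ through a generic point of $L$.

\begin{question}\label{question}
Suppose that a smooth isotopy of $X$ carries a monotone torus $L$ to a monotone torus $L'$, and carries $W_L$ to $W_{L'}$. Are $L$ and $L'$ Hamiltonian isotopic? Do such tori $L'$ at least fall into finitely many Hamiltonian isotopy classes?
\end{question}

Both answers are negative.

\begin{thm}\label{main}
Let $(X,\omega)$ be monotone of degree at most $4$. There are a monotone Lagrangian torus $L\subset X$ and a symplectomorphism $\phi$, smoothly isotopic to the identity, such that the tori $L_k=\phi^k(L)$, $k\in\mathbb Z$, have the following properties.
\begin{enumerate}[(i),itemsep=0pt]
\item Any two are related by a smooth isotopy of $X$ that identifies their disk potentials.
\item Any two are isotopic through Lagrangian tori.
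\item No two are Hamiltonian isotopic.
\end{enumerate}
In degree at least $5$ there is no such pair $(L,\phi)$.
\end{thm}

We now describe the invariant behind (iii). Fix $4\leqslant m\leqslant 7$, and let $X$ be the blow-up of $\PP^1\times\PP^1$, with coordinates $(x,z)$, at points $p_1,\dots,p_m$ in general position. This is a del Pezzo surface of degree $8-m$. Give it a K\"ahler form $\omega$ in the class $c_1$. The map $z:X\to\PP^1$ is a conic fibration with the $m$ distinct critical values $a_i=z(p_i)$. Put
\[
\Sigma=\PP^1\setminus\{a_1,\dots,a_m\}.
\]
Write $\PMod(\Sigma)$ for the pure mapping class group, and $\Symp_h(X)$ for the group of symplectomorphisms that act trivially on homology.

\begin{thm}\label{invariant}
There are a surjective homomorphism $\rho:\pi_0\Symp_h(X)\to\PMod(\Sigma)$ and, for every monotone Lagrangian torus $L\subset X$, an unoriented free homotopy class $\gamma(L)$ of loops in $\Sigma$, such that the following hold.
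\begin{enumerate}[(a),itemsep=0pt]
\item $\gamma(\phi(L))=\rho(\phi)\gamma(L)$ for all $\phi\in\Symp_h(X)$. In particular, $\gamma(L)$ depends only on the Hamiltonian isotopy class of $L$.
\item If $z(L)\subset\Sigma$, then $\gamma(L)$ is represented by a generator of the image of $z_*:\pi_1(L)\to\pi_1(\Sigma)$.
\end{enumerate}
\end{thm}

\begin{proof}[Outline of the proofs]
The conic fibration persists for every compatible almost complex structure $J$. Its punctured base is identified with $\Sigma$ up to isotopy, because the space of all $J$ is contractible. The components of the singular fibers have area $1$, which is also the least positive area of a surface with boundary on $L$. They therefore cannot break when we stretch the neck around $L$. It follows that the structures $J$ whose singular fibers miss $L$ form a nonempty \emph{connected} set. Projecting $L$ to the base for any such $J$ defines $\gamma(L)$.

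It remains to find one monotone torus whose loop has at least two punctures on each side. We place the $p_i$ close to the corners of $\PP^1\times\PP^1$ and construct a K\"ahler form for which $\{|x|=|z|=1\}$ is monotone. Its loop is the unit circle, and Dehn twists of $\Sigma$ move this circle to infinitely many positions.
\end{proof}

Several ingredients come from earlier work. The construction of $\rho$ and the proof of its surjectivity adapt Seidel's argument for the surface of degree four \cite{Se08}. Neck stretching was used to separate exceptional spheres from Lagrangian tori by Welschinger \cite{We}, and from Lagrangian spheres, in families, by Evans \cite{Ev10}. Dimitroglou Rizell, Goodman and Ivrii \cite{DGI} studied tori in $S^2\times S^2$ through their projection to the base of a holomorphic ruling. There the base has no punctures, and the projection is used to unknot the torus.

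\section{Conic fibrations and the local system of punctured spheres}\label{s:conic}

In this section and the next, $(X,\omega)$ is as in Theorem \ref{invariant}. We write $I$ for its complex structure and $\J$ for the contractible space of $\omega$-compatible almost complex structures.

\subsection{Holomorphic conic fibration: review}

Let $F$ and $H$ be the classes of the general fibers of $z$ and $x$, and let $E_i$ be the exceptional classes. Set
\[
E_i'=F-E_i,\qquad S=H-E_1 .
\]
The classes $E_i$, $E_i'$ and $S$ have area $1$ and square $-1$, and they are represented by $I$-holomorphic spheres. The class $F$ has area $2$ and square $0$, and $F\cdot S=1$.

The next lemma is standard. We give the proof because we need it for all $J$, not only for generic $J$. We use Gromov compactness, positivity of intersections and the adjunction formula \cite{MS}. We also use automatic transversality: an embedded $J$-sphere with $c_1\geqslant1$ in a four-manifold is regular \cite{HLS}.

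\begin{lem}\label{curves}
Let $J\in\J$.
\begin{enumerate}[(a),itemsep=0pt]
\item Each of the classes $E_i,E_i',S$ contains a unique $J$-sphere. This sphere is embedded and varies smoothly in smooth families of $J$.
\item Through each point of $X$ passes exactly one image of a genus zero stable $J$-curve of class $F$. We call it a \emph{fiber}. The reducible fibers are the $m$ curves $\Phi_i(J)$ formed by the spheres in the classes $E_i$ and $E_i'$.
\item The sphere $C_J$ in the class $S$ meets each fiber in exactly one point. The resulting projection $\pi_J:X\to C_J\subset X$ is jointly continuous in $J$ and the point of $X$.
\end{enumerate}
\end{lem}

\begin{proof}
All areas are integers, so a sphere of area $1$ is simple and cannot degenerate. In the classes of (a) it is embedded by adjunction, hence regular. It is unique because its square is negative. The set of $J$ for which it exists is thus open and closed, and it contains $I$. Smooth dependence follows from the implicit function theorem.

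The genus zero Gromov--Witten invariant of $F$ with one point constraint is $1$, as one sees using $I$. So a stable $J$-curve of class $F$ passes through every point. Since $F$ is primitive of area $2$, its image is either a simple sphere or the union of two distinct spheres of area $1$ that meet. In the second case let $A,A'$ be their classes. Adjunction gives $A^2\geqslant-1$ and $A'^2\geqslant-1$, while $A\cdot A'\geqslant1$. From
\[
0=F^2=A^2+A'^2+2A\cdot A'
\]
we get $A^2=-1$ and $A\cdot F=0$. Hence $A=kF\pm E_i$ for some $k$ and $i$, and $c_1(A)=1$ gives $A=E_i$ or $A=E_i'$. Conversely, each $\Phi_i(J)$ is a fiber, as $E_i\cdot E_i'=1$. Two different fibers have no common component, so they are disjoint because $F^2=0$. This proves (b).

The sphere $C_J$ is not a component of a fiber and $S\cdot F=1$, so it meets each fiber once. Suppose $(J_\nu,y_\nu)\to(J,y)$. Every Gromov limit of the $J_\nu$-fibers through $y_\nu$ is the $J$-fiber through $y$, and $C_{J_\nu}\to C_J$. So every accumulation point of $\pi_{J_\nu}(y_\nu)$ equals $\pi_J(y)$.
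\end{proof}

\subsection{The local system}

Let $q_i(J)$ be the point $C_J\cap\Phi_i(J)$, and put
\[
\Sigma_J=C_J\setminus\{q_1(J),\dots,q_m(J)\}.
\]
The points $q_i(J)$ are distinct. Each is a transverse intersection of two spheres from Lemma \ref{curves}(a), so it varies smoothly with $J$. Hence the surfaces $\Sigma_J$ form a locally trivial bundle over any smooth finite-dimensional family in $\J$. Transport along a path from $J$ to $J'$ gives an isotopy class of diffeomorphisms
\[
\tau(J,J'):\Sigma_J\to\Sigma_{J'}
\]
that preserve the orientation and the labels of the punctures. It does not depend on the path, since $\J$ is simply connected. We identify $\Sigma_I$ with $\Sigma$ by means of $z$, so that $\pi_I=z$.

An element $\phi\in\Symp_h(X)$ carries the $J$-curves of Lemma \ref{curves} to the $\phi_*J$-curves in the same classes. Therefore
\begin{equation}\label{natural}
\pi_{\phi_*J}\circ\phi=\phi\circ\pi_J,\qquad
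\tau(\phi_*J,\phi_*J')\circ\phi=\phi\circ\tau(J,J').
\end{equation}
Define
\begin{equation}\label{rho}
\rho(\phi)=\tau(\phi_*I,I)\circ\phi|_{\Sigma_I}\ \in\ \PMod(\Sigma).
\end{equation}
By \eqref{natural} this is a homomorphism. If $\phi_t$ is a symplectic isotopy with $\phi_0=\mathrm{id}$, then $\phi_t|_{\Sigma_I}$ trivializes the bundle along the path $(\phi_t)_*I$, and so $\rho(\phi_1)=1$. Thus $\rho$ is defined on $\pi_0\Symp_h(X)$.

\subsection{Braiding the singular fibers}

\begin{prop}\label{onto}
Every element of $\PMod(\Sigma)$ equals $\rho(\phi)$ for a symplectomorphism $\phi$ that is smoothly isotopic to the identity.
\end{prop}

\begin{proof}
Write $\Conf_m$ for ordered configuration spaces. A loop $a(t)$ in $\Conf_m(\PP^1)$ based at $(a_1,\dots,a_m)$ extends to an isotopy $g_t$ of $\PP^1$ with $g_0=\mathrm{id}$ and $g_t(a_i)=a_i(t)$. The class $[g_1]\in\PMod(\Sigma)$ depends only on the homotopy class of the loop. Every class arises in this way, because $\mathrm{Diff}^+(S^2)$ is connected.

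The $m$-tuples in general position form the complement $\mathcal C$ of a proper algebraic subset of $(\PP^1)^m\times\Conf_m(\PP^1)$. So $\pi_1(\mathcal C)\to\pi_1(\Conf_m(\PP^1))$ is onto, and we may assume that $a_i(t)=z(p_i(t))$ for a smooth loop $p(t)$ in $\mathcal C$ based at $(p_1,\dots,p_m)$.

Let $(X_t,I_t)$ be the blow-up at $p(t)$. K\"ahler forms in the class $c_1$ form a convex set, so there is a smooth family $\omega_t$ of them with $\omega_0=\omega_1=\omega$. Moser's argument gives a smooth family of symplectomorphisms $\phi_t:(X,\omega)\to(X_t,\omega_t)$ with $\phi_0=\mathrm{id}$. Put $\phi=\phi_1$. The blow-ups form a smooth bundle over all of $\Conf_m(\PP^1\times\PP^1)$, which is simply connected. Hence $\phi$ is smoothly isotopic to the identity.

The path $J_t=\phi_t^*I_t$ in $\J$ runs from $I$ to $\phi^*I$. The map $z\circ\phi_t$ identifies $\Sigma_{J_t}$ with $\PP^1\setminus\{a_i(t)\}$. Therefore $\tau(I,\phi^*I)=\phi^{-1}\circ g_1$, and \eqref{rho} gives
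\[
\rho(\phi^{-1})=\tau(\phi^*I,I)\circ\phi^{-1}=[g_1]^{-1}. \qedhere
\]
\end{proof}

\section{Neck stretching and the loop of a monotone torus}\label{s:loop}

Fix a monotone Lagrangian torus $L\subset X$. As $L$ is orientable, its Maslov class is even. So
\begin{equation}\label{integral}
\omega\big(H_2(X,L)\big)\subset\mathbb Z .
\end{equation}

\subsection{Holomorphic buildings: review}

Choose a flat metric on $L$, and let $N\subset X$ be a small closed Weinstein disk bundle for it. The Reeb flow on $\partial N$ is Morse--Bott. Its closed orbits project to closed geodesics of $L$, none of which is contractible in $L$.

Fix a compatible almost complex structure on a slightly larger disk bundle which is cylindrical in a collar of $\partial N$. Call $J\in\J$ \emph{adapted} if it agrees with this structure there. Inserting a neck of length $R$ along $\partial N$ turns an adapted $J$ into a structure $J^R\in\J$, equal to $J$ outside the collar.

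Let $J_\nu\to J$ be a smoothly convergent sequence of adapted structures, let $R_\nu\to\infty$, and let $u_\nu$ be $J_\nu^{R_\nu}$-spheres in a fixed class $A\neq0$. By the compactness theorem of symplectic field theory \cite{BEHWZ,CM05}, a subsequence converges to a holomorphic building. Its top level lies in $X\setminus L$, its middle levels lie in $\mathbb R\times\partial N$, and its bottom level lies in $T^*L$. Some levels may be empty. We use three properties of the limit; see \cite[\S2]{CM18} and \cite[\S2]{DGI} for this setting.
\begin{enumerate}[(B1),itemsep=0pt]
\item The domains glue, along nodes and along punctures with matching Reeb orbits, to a connected nodal surface of genus zero.
\item Each nonconstant top component compactifies to a surface in $X$ whose boundary, if any, consists of closed geodesics of $L$. It has positive area. The classes of these surfaces add up to the image of $A$ in $H_2(X,L)$.
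\item If only the top level is present, then $u_\nu$ misses $L$ for large $\nu$.
\end{enumerate}

\subsection{Separating the singular fibers from the torus}

Define
\[
\J_L=\{J\in\J\mid \Phi_i(J)\cap L=\varnothing\ \text{for all } i\}.
\]

\begin{lem}\label{stretch}
Let $J_t$, $t\in[0,1]$, be a smooth path of adapted structures. If $R$ is large enough, then $J_t^R\in\J_L$ for all $t$.
\end{lem}

\begin{proof}
Otherwise there are $R_\nu\to\infty$, $t_\nu\to t$ and $J_{t_\nu}^{R_\nu}$-spheres that meet $L$ and lie in one fixed class $E_i$ or $E_i'$. Pass to a limit building. The total area is $1$. By (B2) and \eqref{integral} there is exactly one nonconstant top component $v$.

Suppose that $v$ has a puncture. By (B1), the corresponding circle separates the glued domain. Consider the side that does not contain $v$. It has no component in the top level: such a component would be joined, within the top level, to a component with a puncture, and only $v$ has punctures there. This side is therefore a nodal disk lying in the middle and bottom levels. Its projection to $L$ contracts a closed geodesic, which is impossible.

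So $v$ has no puncture. By connectedness the building has only a top level. This contradicts (B3).
\end{proof}

\begin{prop}\label{connected}
The set $\J_L$ is nonempty, and any two of its elements are joined by a piecewise smooth path in $\J_L$.
\end{prop}

\begin{proof}
Lemma \ref{stretch} for a constant path shows that $\J_L\neq\varnothing$. Now let $K_0,K_1\in\J_L$. Choose a neighborhood $U$ of $L$ whose closure misses all the curves $\Phi_i(K_0)$ and $\Phi_i(K_1)$, and take the disk bundles above inside $U$.

For $j=0,1$, let $\mathcal K_j$ be the set of $J\in\J$ that agree with $K_j$ outside $U$. It is path connected. The curves $\Phi_i(K_j)$ are $J$-holomorphic for every $J\in\mathcal K_j$. By uniqueness they are the curves $\Phi_i(J)$, and hence $\mathcal K_j\subset\J_L$.

Pick adapted structures $J_j\in\mathcal K_j$ and join them by a path $J_t$ of adapted structures. For large $R$, the path $J_t^R$ lies in $\J_L$ by Lemma \ref{stretch}. It starts in $\mathcal K_0$ and ends in $\mathcal K_1$.
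\end{proof}

\subsection{The loop invariant}

For $J\in\J_L$ we have $\pi_J(L)\subset\Sigma_J$. Consider the homotopy class
\[
\kappa_L=\tau(J,I)\circ\pi_J|_L\ :\ L\to\Sigma .
\]
By Lemma \ref{curves}(c), a path in $\J_L$, together with a trivialization of the surfaces $\Sigma_J$ along it, gives a homotopy between these maps. So $\kappa_L$ is independent of $J$, by Proposition \ref{connected}. The group $\pi_1(\Sigma)$ is free, and therefore the image of $\pi_1(L)\cong\mathbb Z^2$ in it is cyclic.

\begin{defn}
The \emph{loop} $\gamma(L)$ is the unoriented free homotopy class of a generator of $(\kappa_L)_*\pi_1(L)$.
\end{defn}

\begin{proof}[Proof of Theorem \ref{invariant}]
Surjectivity of $\rho$ is Proposition \ref{onto}. In (b) we have $I\in\J_L$, so $\kappa_L=z|_L$. For (a), take $J\in\J_L$. Then $\phi_*J\in\J_{\phi(L)}$, and \eqref{natural} gives
\begin{align*}
\kappa_{\phi(L)}\circ\phi|_L
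&=\tau(\phi_*I,I)\circ\tau(\phi_*J,\phi_*I)\circ\phi\circ\pi_J|_L\\
&=\tau(\phi_*I,I)\circ\phi\circ\tau(J,I)\circ\pi_J|_L=\rho(\phi)\circ\kappa_L . \qedhere
\end{align*}
\end{proof}

\section{Explicit construction of the monotone torus}\label{s:torus}

\subsection{Strategy}

We are still free to choose the points $p_i$ and the K\"ahler form. We fix the torus first, namely
\[
L=\{|x|=|z|=1\},
\]
and fit the other data to it. Our goal is the following.

\begin{prop}\label{model}
For $4\leqslant m\leqslant 7$ there are points $p_1,\dots,p_m$ in general position and a K\"ahler form $\omega\in c_1(X)$ such that:
\begin{enumerate}[(a),itemsep=0pt]
\item no $a_i$ lies on the unit circle, and at least two lie on each side of it;
\item $L$ is a monotone Lagrangian torus;
\item $L$ is Lagrangian isotopic to a torus inside a symplectically embedded open polydisk.
\end{enumerate}
\end{prop}

We write down four sections of $-5K$ on a degenerate surface. They persist on nearby del Pezzo surfaces and are almost monomials near $L$. A cutoff then makes the associated metric exactly torus invariant there. This is in the spirit of tori obtained from toric degenerations \cite{NNU}, and of the K\"ahler forms adapted to totally real submanifolds by Duval and Sibony \cite{DS}. The benefit of the present model is that the conic fibration stays visible as the coordinate $z$.

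\subsection{Toric geometry of a degenerate surface}

For a primitive vector $v$, let $D_v$ be the toric divisor along which $x^{n_1}z^{n_2}$ has order $\langle n,v\rangle$. Starting from $\PP^1\times\PP^1$, perform toric blow-ups that add the rays
\[
(1,-1),\quad (2,-1),\quad (-1,1),\quad (-1,2),\quad (-1,-1)
\]
in this order. After these five steps, the rays and the self-intersection numbers of their divisors are
\[
\begin{array}{ccccccccc}
(1,0)&(0,1)&(-1,2)&(-1,1)&(-1,0)&(-1,-1)&(0,-1)&(1,-1)&(2,-1)\\
-2&-2&-1&-2&-2&-1&-2&-2&-1 .
\end{array}
\]
Fix a small $\epsilon>0$. As the sixth step, blow up the point of $D_{(2,-1)}$ where $1+\epsilon xz^2=0$. As the seventh, blow up the point of $D_{(-1,2)}$ where $1+\epsilon x^2z=0$. The centers lie over the following points $(x,z)$:
\begin{equation}\label{corners}
(0,\infty)\ \text{in steps }1,2,6;\qquad (\infty,0)\ \text{in steps }3,4,7;\qquad (\infty,\infty)\ \text{in step }5 .
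\end{equation}

Let $Y$ be the surface obtained after $m$ steps. The bivector
\[
\theta=x\partial_x\wedge z\partial_z
\]
is a section of $-K_Y$. Its divisor $D$ is the toric boundary if $m\leqslant5$, and the strict transform of that boundary if $m>5$. The components of $D$ are smooth rational curves of square at least $-2$, so $-K_Y$ is nef. It is big because $K_Y^2=8-m>0$. The Kawamata--Viehweg vanishing theorem gives
\begin{equation}\label{vanish}
H^1(Y,-5K_Y)=0 .
\end{equation}

Define a constant $c$ and three monomials by
\[
(c;f_1,f_2,f_3)=
\begin{cases}
(14;\ x^5z^5,\ x^4z^5,\ x^5z^4) & \text{if } m=4,\\
(7;\ x^2z^3,\ x^3z^2,\ x^2z^2) & \text{if } m\geqslant5.
\end{cases}
\]
In both cases $f_1f_2f_3=(xz)^c$. Put
\[
f_0=\sqrt c\,\Big(\frac1{xz}+\epsilon x+\epsilon z\Big).
\]

\begin{lem}\label{sections}
Each $f_j\theta^5$ is a holomorphic section of $-5K_Y$.
\end{lem}

\begin{proof}
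Every exponent $n$ that occurs satisfies $\langle n,v\rangle\geqslant-5$ for all the rays $v$ present. (For $m=4$ the ray $(-1,-1)$ is absent.) This settles the components of $D$. It remains to see that the $f_j$ have no pole along the exceptional curves of steps 6 and 7.

For $m\geqslant5$, the exponents of $f_1,f_2,f_3$ pair nonnegatively with $(2,-1)$ and $(-1,2)$. So these monomials are regular at both centers. For the sixth center write
\[
f_0/\sqrt c=(xz)^{-1}(1+\epsilon xz^2)+\epsilon x .
\]
The function $(xz)^{-1}$ has a simple pole along $D_{(2,-1)}$, the factor $1+\epsilon xz^2$ vanishes at the center, and $x$ is regular there. So $f_0$ has no pole along the exceptional curve. Exchanging $x$ and $z$ treats the seventh center.
\end{proof}

\subsection{The K\"ahler form}

If $m=4$, let $Z=\PP^1\times\PP^1$ and set
\[
(s,t)=(1/x,1/z),\qquad V=\{|s|\leqslant2,\ |t|\leqslant2\}\subset Z .
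\]
If $m\geqslant5$, let $Z$ be the blow-up of $\PP^1\times\PP^1$ at $p_5=(\infty,\infty)$ and set
\[
(s,t)=(x/z,1/z),\qquad V=\{\tfrac12\leqslant|s|\leqslant2,\ |t|\leqslant2\}\subset Z .
\]
In both cases $(s,t)$ are holomorphic coordinates near the compact set $V$. The surface $Y$ is an iterated blow-up of $Z$, and by \eqref{corners} all its centers lie over points outside $V$. The closure $Q\subset Z$ of $\{1\leqslant|x|=|z|<\infty\}$ lies in the interior of $V$.

Sections $\sigma_j$ of a line bundle without common zeros define a Hermitian metric by $\|\sigma\|^2=|\sigma|^2/\sum|\sigma_j|^2$. Its curvature is positive wherever the $\sigma_j$ give an immersion into projective space. Let $h_0$ be the metric on $-5K_Z|_V$ defined by the four sections $f_j\theta^5$ with $\epsilon=0$. The section $f_1\theta^5$ has no zero on $V$, and $f_2/f_1=s$ and $f_3/f_1=t$. So $h_0$ is well defined and has positive curvature. Where $x,z\in\mathbb C^*$, we have $\|\theta^5\|^2_{h_0}=e^{-\psi}$ with
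\[
\psi=\log\big(c\,|xz|^{-2}+|f_1|^2+|f_2|^2+|f_3|^2\big).
\]
The function $\psi$ depends only on $|x|$ and $|z|$. The identity $f_1f_2f_3=(xz)^c$ shows that
\begin{equation}\label{critical}
d\psi=0\quad\text{at every point of } L .
\end{equation}

\begin{proof}[Proof of Proposition \ref{model}]
\emph{Step 1: the surface.} The iterated blow-ups of $Z$ with a given number of steps form a smooth projective family over an irreducible base. To construct it, start from $Z$ over a point, and repeatedly replace a family $\mathcal X\to\mathcal B$ by the blow-up of the diagonal in $\mathcal X\times_{\mathcal B}\mathcal X$, viewed as a family over $\mathcal X$. One fiber is $Y$. The fibers over a dense open subset are blow-ups of $\PP^1\times\PP^1$ at $m$ distinct points in general position.

Let $X$ be such a fiber close to $Y$. Then $V\subset X$, and (a) follows from \eqref{corners}. By \eqref{vanish} and cohomology and base change, the sections of Lemma \ref{sections} extend holomorphically to the fibers near $Y$. This gives sections $\sigma_0,\dots,\sigma_3$ of $-5K_X$, and they converge to the $f_j\theta^5$ uniformly near $V$ as $X$ tends to $Y$.

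\smallskip
\emph{Step 2: the form.} The bundle $-5K_X$ is very ample. Let $h_1$ be the metric defined by $\sigma_0,\dots,\sigma_3$ together with $\delta$ times a basis of $H^0(X,-5K_X)$, where $\delta>0$. It has positive curvature. On $V$ write $h_1=e^{-u}h_0$. We can make $\|u\|_{C^2(V)}$ as small as we like by first choosing $\epsilon$ small, then $X$ close to $Y$, and then $\delta$ small.

Let $\chi$ be a cutoff function, fixed in advance, which is supported in the interior of $V$ and equals $1$ near $Q$. Put $h=e^{\chi u}h_1$. Outside $V$ this is $h_1$, and on $V$ it is $e^{-(1-\chi)u}h_0$. So $h$ has positive curvature once $u$ is small, and
\[
\omega=\tfrac15\,c_1(-5K_X,h)
\]
is a K\"ahler form in the class $c_1(X)$. Near $Q$ we have $h=h_0$.

\smallskip
\emph{Step 3: monotonicity.} Near each torus $T_r=\{|x|=|z|=r\}$, $1\leqslant r<\infty$, we have $\omega=\frac{i}{10\pi}\partial\bar\partial\psi$. Since $\psi$ is torus invariant, every $T_r$ is Lagrangian. This includes $L=T_1$.

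The form $\omega$ is the Chern form of the metric $h^{1/5}$ on $\Lambda^2_{\mathbb C}TX$. Near $L$, the Chern connection has connection form $-\frac15\partial\psi$ in the frame $\theta$. By \eqref{critical}, $\theta$ is parallel along $L$. The area of a surface with boundary on $L$ is therefore the relative Chern number of $\Lambda^2_{\mathbb C}TX$ with respect to $\theta$. Along $L$, the bivector $\theta=-(ix\partial_x)\wedge(iz\partial_z)$ spans the real line $\Lambda^2_{\mathbb R}TL$. So this relative Chern number is half the Maslov index, which proves (b).

\smallskip
\emph{Step 4: shrinking the torus.} The tori $T_r$ form a Lagrangian isotopy. If $m=4$, they converge to the point $(\infty,\infty)$ as $r\to\infty$, and (c) follows from Darboux's theorem. If $m\geqslant5$, they converge to the circle $\{|s|=1,\ t=0\}$ in the exceptional sphere over $p_5$. This circle lies in the interior of a closed symplectic disk in that sphere. By the symplectic neighborhood theorem it has an open neighborhood symplectomorphic to a polydisk, and this neighborhood contains $T_r$ for large $r$.
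\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose the degree is $8-m\leqslant4$. By uniqueness of the monotone form, we may take $(X,\omega,L)$ from Proposition \ref{model}. By Theorem \ref{invariant}(b), the loop $\gamma=\gamma(L)$ is the unit circle.

Choose a simple closed curve $\eta\subset\Sigma$ that encloses exactly two punctures, one from each side of $\gamma$. Each side of $\eta$ then contains punctures from both sides of $\gamma$, so the geometric intersection number $i(\eta,\gamma)$ is positive. By Proposition \ref{onto} there is a symplectomorphism $\phi$, smoothly isotopic to the identity, such that $\rho(\phi)$ is the Dehn twist $t_\eta$.

The disk potential is natural under symplectomorphisms. Hence a smooth isotopy from the identity to $\phi^{k-j}$ carries $(L_j,W_{L_j})$ to $(L_k,W_{L_k})$. This is (i).

By Theorem \ref{invariant}(a), $\gamma(L_k)=t_\eta^k(\gamma)$. By \cite[Proposition 3.2]{FM},
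\[
i\big(t_\eta^j(\gamma),t_\eta^k(\gamma)\big)=|j-k|\;i(\eta,\gamma)^2 .
\]
So the simple loops $\gamma(L_k)$ are pairwise non-homotopic, which proves (iii).

For (ii), Proposition \ref{model}(c) gives a polydisk $P\subset\mathbb C^2$ centered at $0$, a symplectic embedding $\iota:P\to X$ and a Lagrangian torus $T\subset P$ such that $L$ is Lagrangian isotopic to $\iota(T)$. By scaling, $L$ is Lagrangian isotopic to $\iota(\lambda T)$, and $L_k$ to $\phi^k\iota(\lambda T)$, for every $0<\lambda\leqslant1$. On a sufficiently small ball about $0$, the embeddings $\iota$ and $\phi^k\iota$ are isotopic through symplectic embeddings. This follows from the connectedness of $X$ and of $\mathrm{Sp}(4,\mathbb R)$, together with the Alexander trick. For small $\lambda$ this ball contains $\lambda T$, and (ii) follows.

Finally, suppose the degree is at least $5$. Then $\Symp_h(X)$ is connected. This is due to Gromov \cite{Gr} for $\mathbb{CP}^2$ and $S^2\times S^2$, and it is proved in \cite{AM,LP,Ev11} for the blow-ups of $\mathbb{CP}^2$ at one, two, and three or four points respectively. Since $H^1(X;\mathbb R)=0$, every symplectomorphism that is smoothly isotopic to the identity is Hamiltonian. So (iii) cannot hold.
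\end{proof}

\appendix
\section{Further remarks}

\subsection{Monotone isotopies and other tori}

The boundary map $H_2(X,L)\to H_1(L)$ is onto. An isotopy through monotone tori therefore has zero flux and is Hamiltonian. It follows that every Lagrangian isotopy between two different tori $L_k$ passes through tori that are not monotone.

The phenomenon is not special to the torus of \S\ref{s:torus}. Let $L'\subset X$ be any monotone torus whose loop is neither trivial nor a power of a loop around one puncture. A pseudo-Anosov class has no periodic free homotopy class of this kind. Choose $\phi$ as in Proposition \ref{onto} with $\rho(\phi)$ pseudo-Anosov. The tori $\phi^k(L')$ then satisfy (i) and (iii) of Theorem \ref{main}.

\subsection{Limits of the method}

Our tori are all related by symplectomorphisms. The argument therefore says nothing about whether the potential determines a monotone torus up to symplectomorphism. It also leaves Question \ref{question} untouched in degree at least five, where Theorem \ref{main} only excludes examples of the present kind.

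\end{document}
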